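\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Sys}{\mathcal{S}}
\newcommand{\xx}{\mathbf x}
\newcommand{\ttt}{\mathbf t}
\newcommand{\Hom}{\operatorname{Hom}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Exact Universality of Slack Realization Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which sets occur as slack realization spaces of polytopes. In every dimension $d\geq 4$ they are, up to rational equivalence, exactly the nonempty primary basic semialgebraic sets defined over $\QQ$. No stabilization is involved, and the equivalence comes from an isomorphism of rings, so it also controls the slack ideal. In particular, there are infinitely many projectively unique $4$-polytopes, which disproves a conjecture of McMullen and Shephard, and there are $4$-polytopes whose slack ideal is not radical.
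\end{abstract}

\maketitle

\section{Introduction}

A basic question about a polytope is how much of its shape is dictated by its face lattice. The answer is recorded in its realization space, which is a primary basic semialgebraic set, that is, the solution set of finitely many polynomial equations and strict inequalities. In dimension at most three this space is a cell, by the work of Steinitz. Mn\"ev \cite{Mnev} showed that in high dimensions every primary basic semialgebraic set over $\QQ$ occurs up to \emph{stable equivalence}, and Richter-Gebert \cite{RG96} proved the same for $4$-polytopes. There are scheme-theoretic versions for point configurations \cite{Laf,LV}. All of these theorems allow the given set to be enlarged by an uncontrolled number of free parameters.

These parameters hide a great deal. For instance, stable equivalence cannot detect whether a polytope is \emph{projectively unique}, meaning that it has only one realization up to projective transformations. Perles and Shephard \cite{PS74} asked whether each dimension has only finitely many such polytopes, and McMullen and Shephard conjectured that in dimension four there are just the eleven found by Shephard \cite{McM}. Adiprasito and Ziegler \cite{AZ15} constructed infinitely many in each dimension $d\geq 69$, as well as infinitely many $4$-polytopes whose realization spaces have dimension at most $96$. Adiprasito and Padrol \cite{AP16} showed that every polytope with algebraic vertices is a face of a projectively unique polytope of larger dimension. To our knowledge, the dimensions $4\leq d\leq 68$ have remained open.

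Gouveia, Macchia, Thomas and Wiebe \cite{GMTW19} gave an explicit model for the realizations of a polytope $P$ modulo projective transformations. They proved that these correspond to the positive points of the variety of the \emph{slack ideal} $I_P$ of \cite{GPRT17}, taken up to row and column scalings. This quotient is the \emph{slack realization space} of $P$. Their theorem shows that it is described by polynomial equations and strict inequalities, but does not say which sets or ideals arise. In \cite{GMTW20} they found the first slack ideal that is not prime, in dimension eight.

\subsection{Our contribution}
We complete the description in \cite{GMTW19} by proving its converse. Let $X$ be any nonempty set defined by equations and strict inequalities over $\QQ$, and let $d\geq 4$. Theorem~\ref{thm:main} gives infinitely many $d$-polytopes whose slack realization space is rationally equivalent to $X$ itself. Moreover, the part of the slack scheme with nonzero coordinates is, modulo scalings, isomorphic to a Zariski open neighborhood of $X$ in the scheme of the given equations. The bound $d\geq 4$ is optimal.

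Taking $X$ to be a point settles the problem of Perles and Shephard in all remaining dimensions and disproves the McMullen--Shephard conjecture. Taking the equation $x^2=0$ gives a slack ideal that is not radical; we know of no earlier example. We also find that the classical realization space of a $4$-polytope can be made homeomorphic to $X\times\RR^4$.

Our polytopes are products of two polygons with many small pieces cut off by hyperplanes through vertices. Such a product has linearly many degrees of freedom but quadratically many places to cut. Each cut imposes conditions and introduces no new parameter. The polytopes have millions of vertices, and we make no attempt to find small ones.

Several ingredients have precedents. Computing with the edge slopes of a polygon is the method of \cite{RG96}, and letting a few elements determine arbitrarily many others is the principle behind \cite{AZ15}. Normal forms with variables in a small range, and squaring by means of inversions, appear in \cite{AAM}. The recurrence in Lemma~\ref{lem:ruler} is that of affinely regular polygons \cite{Cox}.

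\subsection{Organization of the paper}
Section~\ref{sec:bg} recalls the slack model and sets it up over local rings. In Section~\ref{sec:polygons} we translate a system of equations and inequalities into parallelism conditions on a convex polygon. In Section~\ref{sec:products} we enforce these conditions by the face lattice of a $4$-polytope and prove the main theorem. Section~\ref{sec:apps} contains the applications.

\section{Background: Slack Matrices and Polynomial Systems}\label{sec:bg}

Let $P$ be a labelled $d$-polytope with $v$ vertices and $f$ facets. A \emph{slack matrix} $S_P$ lists the values of the facet-defining affine functions, taken nonnegative on $P$, at the vertices. Replacing its nonzero entries by distinct variables gives the matrix $S_P(\xx)$. The slack ideal $I_P\subset\CC[\xx]$ is the ideal of $(d+2)$-minors of $S_P(\xx)$, saturated by the product of the variables. We write $\VV_+(I_P)$ for its set of positive zeros, viewed as matrices.

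\begin{theorem}[{\cite[Theorem 3.2, Corollary 3.4, Theorem 3.6]{GMTW19}}]\label{thm:GMTW}
The slack realization space $\VV_+(I_P)/(\RR^v_{>0}\times\RR^f_{>0})$ is in bijection with the projective equivalence classes of realizations of $P$. The matrices in $\VV_+(I_P)$ with the all-ones vector in their column span are the slack matrices of realizations of $P$. Modulo column scalings, they form a space rationally equivalent to the classical realization space $\mathcal R(P)$, in which an affine basis of vertices is fixed.
\end{theorem}

Here a \emph{rational equivalence} is a homeomorphism that is given by rational functions in both directions. We will use a finer notion. A \emph{system} $\Sys$ is a finite list of equations $f_i=0$ and inequalities $g_j>0$, where $f_i,g_j\in\QQ[x_1,\dots,x_m]$. Let $X(\Sys)\subseteq\RR^m$ be its solution set, and let $\QQ[\Sys]$ be the ring $\QQ[x_1,\dots,x_m]/\langle f_i\rangle$ with all $g_j$ inverted.

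\begin{definition}
A system $\Sys'$ \emph{encodes} $\Sys$ if there is an isomorphism $\QQ[\Sys']\cong\QQ[\Sys][1/D]$, where $D$ has no zero on $X(\Sys)$, under which $X(\Sys')$ corresponds exactly to $X(\Sys)$.
\end{definition}

This relation is transitive. It implies that $X(\Sys')$ and $X(\Sys)$ are rationally equivalent, by functions with rational coefficients and nonvanishing denominators.

The variables of $S_P(\xx)$ are the edges of the bipartite graph of vertex-facet non-incidences. Fix a spanning forest $T$ of this graph. A matrix with invertible entries on the support of $S_P$ has exactly one rescaling whose entries in $T$ equal $1$, and the entries of this \emph{normalization} are Laurent monomials in the original ones. The \emph{slack system} of $P$ says that the $(d+2)$-minors of $S_P(\xx)$ vanish, that the variables in $T$ equal $1$, and that all variables are positive. Its solution set $\Sigma_P$ is thus the slack realization space. We denote its ring by $R_P$. Normalization gives an isomorphism
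\begin{equation}\label{eq:torus}
\CC[\xx^{\pm1}]/I_P\CC[\xx^{\pm1}]\;\cong\;(R_P\otimes\CC)[z_\tau^{\pm1}:\tau\in T].
\end{equation}

To determine $R_P$ we work over an arbitrary local $\QQ$-algebra $\Lambda$. A reader interested only in the set $\Sigma_P$ may take $\Lambda=\RR$. The \emph{residue} of a vector is its reduction modulo the maximal ideal. We call vectors \emph{independent} if their residues are linearly independent; they then form a basis of a direct summand. A \emph{$\Lambda$-slack matrix} of $P$ has zeros where $S_P$ does, has units elsewhere, and has vanishing $(d+2)$-minors. So $\Hom(R_P,\Lambda)$ is the set of $\Lambda$-slack matrices up to rescaling rows and columns by units.

\begin{lemma}\label{lem:flag}
Every $\Lambda$-slack matrix has the form $(H(p))_{p,H}$, with a vector $p\in\Lambda^{d+1}$ for each vertex and a linear form $H$ for each facet. These are unique up to a change of basis. The vertices of a $k$-face $G$ span a direct summand of rank $k+1$, and the facets containing $G$ span its annihilator.
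\end{lemma}

\begin{proof}
As in \cite[Lemma 3.1]{GMTW19}, a flag through $G$ gives vertices $q_0,\dots,q_d$ and facets $H_0,\dots,H_d$ indexing a triangular submatrix with units on the diagonal, where $q_0,\dots,q_k\in G$ and $H_{k+1},\dots,H_d\supseteq G$. The Schur complement of this submatrix vanishes, which gives the factorization. The $q_i$ and the $H_i$ are bases, which gives uniqueness. By triangularity, $H_{k+1},\dots,H_d$ span the annihilator of $q_0,\dots,q_k$. The last statement follows, since every facet containing $G$ vanishes on every vertex of $G$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $R\to R'$ be a map of $\QQ$-algebras such that $\Hom(R',\Lambda)\to\Hom(R,\Lambda)$ is bijective for every local $\QQ$-algebra $\Lambda$. Then it is an isomorphism.
\end{lemma}

\begin{proof}
Two maps from $R'$ to a ring $C$ that agree on $R$ agree in every localization of $C$ at a prime, so they are equal. Hence $R\to R'$ is an epimorphism, and so is $\iota:R_{\mathfrak p}\to R'_{\mathfrak p}$ for each prime $\mathfrak p$ of $R$. The map $R\to R_{\mathfrak p}$ extends to $R'$, so $\iota$ has a left inverse. Therefore every such $\iota$ is an isomorphism.
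\end{proof}

\section{Polygons from Polynomial Systems}\label{sec:polygons}

Fix a system $\Sys$ with $X(\Sys)\neq\emptyset$. We first bring it into a form that a polygon can express. Implied constants in this section depend only on $\Sys$.

\begin{lemma}\label{lem:normal}
For all large $n$ there is a system $\Sys_n$ that encodes $\Sys$, has $O(n)$ variables and constraints, and all of whose real solutions have coordinates of size $O(2^{-n})$. Each constraint has one of the forms
\[
\textup{(L)}\ \ z-x=3y,\qquad \textup{(S)}\ \ x<0,\qquad
\textup{(I$_j$)}\ \ z\big(3j-(j-1)(j+2)x\big)+7(j+2)x=0,
\]
where $x,y,z$ are variables, not necessarily distinct. The constraints of the last kind have distinct indices $j\in\{40,80,120,\dots\}$, bounded independently of $n$.
\end{lemma}

\begin{proof}
We modify $\Sys$ in steps, each of which produces a system encoding the previous one.

First pass from the variables $\xx$ to $u_0=1/(1+|\xx|^2)$ and $\mathbf u=u_0\xx$. The new constraints are $|\mathbf u|^2+u_0^2=u_0$, $u_0>0$, and the old ones homogenized by $u_0$. The solution set is now bounded.

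Next homogenize all constraints to positive degree with a new variable $\delta$, and add $\delta>0$ and $2^n\delta^2=\delta$. These force $\delta=2^{-n}$, so all solutions have size $O(2^{-n})$. No polynomial has a constant term, and only the last equation depends on $n$.

Since $2xy=(x+y)^2-x^2-y^2$, these polynomials can be evaluated by squarings and rational linear combinations. Introduce a variable for each intermediate value, computing $2^n\delta^2$ from $\delta^2$ by $n$ doublings. Replace each inequality $g>0$ by $w<0$, with a new variable $w=-g$. We are left with constraints (S), homogeneous linear equations, and a fixed number of equations $z=x^2$.

Replace each $z=x^2$ by
\[
(1+x)(1+u)=1,\quad (1-x)(1+u')=1,\quad 2w=u+u',\quad (1-z)(1+w)=1,
\]
with new variables $u,u',w$. The first three equations give $1+w=1/(1-x^2)$, so the fourth says $z=x^2$. This step only inverts $1-x^2$, which has no zero on the solution set for large $n$.

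Assign the indices $j=40,80,\dots$ to the equations of the form $(1+\xi)(1+\eta)=1$. In the new variables
\[
x=-\frac{3j}{(j-1)(j+2)}\,\xi,\qquad z=-\frac{7}{j-1}\,\eta,
\]
which are defined by linear equations, such an equation is equivalent to (I$_j$).

Finally, add a variable $o$ with $o-o=3o$, so that $o=0$. After clearing denominators and introducing partial sums, the linear equations take the forms $z=x+y$ and $z=x$. The first is expressed by $y-o=3w$ and $z-x=3w$ with $w$ new, and the second by $z-x=3o$.

The doublings contribute $O(n)$ variables, with values $O(\delta)$. Every other new variable is a rational function of the homogenized variables that does not depend on $n$ and is regular and zero at the origin. Hence it also has size $O(2^{-n})$.
\end{proof}

Let $(a_k)$ be a cyclic sequence of points in the plane, indexed by an interval of integers, and put $e_i=a_{i+1}-a_i$. A \emph{test} is a triple $(k,i,l)$ with $k<i<i+1<l$ and $k+l=2i+1$. The sequence \emph{passes} the test if $\det(e_i,a_l-a_k)=0$, that is, if the chord $a_ka_l$ is parallel to the edge $a_ia_{i+1}$. The points
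\[
\bar a_k=(k,\,k(k-1))
\]
pass every test, because $\bar a_l-\bar a_k=(l-k)(1,k+l-1)$. More generally, if $a_r=\bar a_r+(t_r,0)$ for $r=k,i,i+1,l$, then
\begin{equation}\label{eq:test}
\det(e_i,a_l-a_k)=2i\big((l-k)(t_{i+1}-t_i)-(t_l-t_k)\big).
\end{equation}

We now encode $\Sys_n$ by displacing some of the points $\bar a_k$. Give each variable its own positive index $j\equiv20\pmod{40}$ and each constraint its own positive index $j\equiv0\pmod{40}$, with (I$_j$) receiving $j$. Choose $K=O(n)$ exceeding all these indices by at least $10$, and let $M=K+1300$. Write $\ttt$ for the vector of variables of $\Sys_n$. The polygon $A(\ttt)$ has vertices $a_{-M},\dots,a_K$. We set $a_k=\bar a_k$ except for the following \emph{displaced} vertices, where $t_r=x$ is short for $a_r=\bar a_r+(x,0)$.
\[
\begin{array}{l|l|l}
\text{object at index }j&\text{displaced vertices}&\text{tests}\\ \hline
\text{variable }x& t_j=t_{j+3}=x&(j,j+1,j+3)\\[2pt]
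\text{(L)}& t_j=x,\ t_{j+2}=y,\ t_{j+3}=z&(j,j+1,j+3)\\[2pt]
\text{(S)}& t_{j+3}=x&\text{none}\\[2pt]
\text{(I$_j$)}& t_{j+5}=x,\ t_{j+4}=z,&(j-2,j-1,j+1),\\
& a_j=\bar a_j+\frac{(j+2)x}{3}(1,2j-2)&(j,j+2,j+5),\ (j-3,j,j+4)
\end{array}
\]
We call the vertex $a_j$ in the last line a \emph{pivot}, and the other displaced vertices of a constraint its \emph{ports}. The \emph{tests of $A$} are those in the table together with the following three families.
\begin{itemize}
\item \emph{Ruler tests}: all $(i-1,i,i+2)$ and $(i-2,i,i+3)$ with indices in $[-M,1]$.
\item \emph{Anchor tests}: for $2\leq l\leq K$, the test $(1-l,0,l)$ if $a_l$ is not a pivot, and also $(-1-l,-1,l)$ if $a_l$ is not displaced.
\item \emph{Link tests}: for each port, the test whose chord joins it to the displaced vertex of its variable whose index has the opposite parity.
\end{itemize}
In a link test, $i$ and $i+1$ are congruent modulo $20$ to numbers in $[10,14]$, so $a_i$ and $a_{i+1}$ are not displaced. For each constraint (S) we also record $(j,j+1,j+3)$ as a \emph{strict test}. It is not counted among the tests of $A$.

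\begin{lemma}\label{lem:polygon}\
\begin{enumerate}
\item Over any $\QQ$-algebra, a sequence $(a_k)$ with $a_k=\bar a_k$ for $k\leq1$ passes all tests of $A$ if and only if it equals $A(\ttt)$ for a solution $\ttt$ of the equations of $\Sys_n$. This $\ttt$ is unique.
\item For large $n$ and all $\ttt\in X(\Sys_n)$, the sequence $A(\ttt)$ lists the vertices of a convex polygon counterclockwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ruler tests hold automatically. The first anchor test says that $a_l=\bar a_l+(t_l,0)$ for some $t_l$, and by \eqref{eq:test} the second says that $t_l=0$. Again by \eqref{eq:test}, the test of a variable says $t_j=t_{j+3}$, and we take this as the value of the variable. The link tests then say that each port carries the value of its variable, and the test of (L) says $z-x=3y$.

For (I$_j$), the first test says that $a_j=\bar a_j+y(1,2j-2)$ for some $y$. The determinants of the other two tests are then
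\[
6y-(2j+4)x\qquad\text{and}\qquad -14y-2z\big(j-(j-1)y\big).
\]
They vanish exactly when $y=(j+2)x/3$ and (I$_j$) holds.

(2) All displacements have size $O(2^{-n})$, and $M=O(n)$. So for $-M\leq i<K$ the edge $e_i$ points to the right and has slope $2i+O(n2^{-n})$. These slopes increase strictly when $n$ is large.
\end{proof}

From now on we fix such an $n$.

\section{Realization Spaces from Products of Polygons}\label{sec:products}

Let $B$ be the polygon with vertices $b_j=\bar a_j$ for $0\leq j\leq N$, where $N$ will be large. The \emph{tests of $B$} are all $(i-1,i,i+2)$ and $(i-2,i,i+3)$ with indices in $[0,N]$. Take $\ttt\in X(\Sys_n)$ and $A=A(\ttt)$. The facets of $A\times B$ are defined by
\[
E_i(a)=\det(a_{i+1}-a_i,a-a_i)\geq0,\qquad F_j(b)=\det(b_{j+1}-b_j,b-b_j)\geq0,
\]
with cyclic indices. We call $(a_k,b_j)$ the \emph{grid vertex} $(k,j)$, in \emph{column} $k$ and \emph{row} $j$.

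We will cut $A\times B$ by affine functions, called \emph{cuts}. Each cut has a \emph{box}, a rectangle in the grid that contains all vertices where the cut is nonpositive and all neighbors of vertices where it is negative.

Let $(k,i,l)$ be a test or a strict test of $A$, and let $j$ be any row. The function $\psi_j(b)=\det(b_{j+1}-b_{j-1},b-b_{j-1})$ is negative at $b_j$, zero at $b_{j\pm1}$, and positive at the other vertices of $B$. The \emph{horizontal cut} for $(k,i,l)$ in row $j$ is
\[
h(a,b)=E_i(a_k)\,\psi_j(b)-\psi_j(b_j)\,E_i(a).
\]
For a test we have $E_i(a_l)=E_i(a_k)$. For the strict test of a constraint $x<0$, formula \eqref{eq:test} gives
\begin{equation}\label{eq:strict}
E_i(a_l)-E_i(a_k)=-2ix>0.
\end{equation}
Convexity of $A$ now determines all signs of $h$. It is negative at $(r,j)$ for $k<r<l$. It is zero at $(k,j)$, $(i,j\pm1)$, $(i+1,j\pm1)$ and, unless the test is strict, at $(l,j)$. It is positive at all other grid vertices. Its box is $[k,l]\times[j-1,j+1]$. \emph{Vertical cuts}, for a test of $B$ in any column, are defined by exchanging the roles of $A$ and $B$.

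\begin{example}\label{ex:twin}
The horizontal cut for $(i-1,i,i+2)$ in row $j$ removes the two vertices $(i,j)$ and $(i+1,j)$ and passes through their six neighbors. It creates a triangular prism and no new vertex. We call the cuts for two ruler tests $(i-1,i,i+2)$ and $(i+2,i+3,i+5)$ in row $j$ a \emph{twin in row $j$}. The two prisms share only the vertex $(i+2,j)$. A twin is given the single box $[i-1,i+5]\times[j-1,j+1]$. A twin in a column is defined in the same way from two tests of $B$.
\end{example}

Three more cuts will distinguish the parabola from other conics. Let $q_c$ be the affine function with $q_c(\bar a_k)=(k-c)^2$ for all $k$. The \emph{calibration cuts} with integer center $(c,c')$ are
\begin{gather*}
C_1=q_c(a)+q_{c'}(b)-5,\qquad C_2=4q_{c+1/2}(a)+4q_{c'+1/2}(b)-50,\\
C_3=q_c(a)+4q_{c'+1/2}(b)-50.
\end{gather*}
We use them only with $[c-8,c+8]\subseteq[-M,1]$ and $[c'-8,c'+8]\subseteq[0,N]$. By convexity they are then positive outside the box $[c-7,c+7]\times[c'-7,c'+7]$, and their signs do not depend on $\ttt$.

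\begin{lemma}\label{lem:layout}
For all large $N$, the following items can be placed with pairwise disjoint boxes:
\begin{enumerate}
\item[(a)] a horizontal cut for each test and each strict test of $A$, and a twin in each column;
\item[(b)] a vertical cut for each test of $B$, and a twin in each row;
\item[(c)] the three calibration cuts, each with its own center.
\end{enumerate}
\end{lemma}

\begin{proof}
An item in (a) has prescribed columns and can use any seven consecutive rows. The number $r$ of these items does not depend on $N$. An item in (b) has at most six prescribed rows and can use any seven consecutive columns in $[-M,1]$. Each row meets at most $13$ items in (b). So we can color these items with $78$ colors in such a way that items of the same color have disjoint rows.

Take the column intervals $U_1=[-M,-M+599]$ and $U_2=[-M+610,-M+1209]$. Take two row intervals $V_1,V_2$ of length $7r$ at cyclic distance at least $10$. No item in (b) meets both $V_1$ and $V_2$. No item in (a) meets both $U_1$ and $U_2$, since it has at most six columns or lies in the columns $[-K-1,K]$.

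Place an item in (a) in $V_1$ if it meets $U_1$, and in $V_2$ otherwise, giving each item its own rows. Place an item in (b) in $U_2$ if it meets $V_1$, and in $U_1$ otherwise, giving each color its own columns. An item in (a) placed in $V_1$ misses $U_2$, while all items in (b) meeting $V_1$ lie in $U_2$. An item in (a) placed in $V_2$ misses $U_1$, while all items in (b) meeting $V_2$ lie in $U_1$. So these boxes are disjoint. Finally, place the calibration cuts at $c=-M+1250$, in disjoint rows outside $V_1\cup V_2$.
\end{proof}

Fix such a placement, and let $P(\ttt)$ be the part of $A(\ttt)\times B$ on which all cuts are nonnegative. A grid vertex \emph{survives} if no cut is negative on it, and is \emph{free} if all cuts are positive on it. A \emph{crossing point} is a zero of a cut on an edge of $A\times B$ at whose endpoints the cut has strictly opposite signs.

\begin{lemma}\label{lem:type}
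The facets of $P(\ttt)$ are given by the $E_i$, the $F_j$ and the cuts. Its vertices are the surviving grid vertices and the crossing points. Its combinatorial type $P$ is the same for all $\ttt\in X(\Sys_n)$. Every row and every column contains a free vertex, and any two consecutive columns have surviving vertices in a common row.
\end{lemma}

\begin{proof}
The cap $(A\times B)\cap\{h\leq0\}$ of a cut $h$ lies in the convex hull of its box. So every other cut is positive on this cap, unless the two cuts form a twin. In that case, by Example~\ref{ex:twin}, the other cut is positive on the cap except at one grid vertex, where it is zero. Hence each cut defines a facet, and a point of $P(\ttt)$ that is not a grid vertex lies on at most one cutting hyperplane. This gives the list of vertices.

The corners of the box of a twin are free, and the whole boundary of this box survives. This proves the last sentence of the lemma, and shows that all $E_i$ and $F_j$ remain facets. The vertex-facet incidences depend only on the signs of the cuts at the grid vertices, which do not depend on $\ttt$.
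\end{proof}

We now show that the combinatorics of $P$ remembers the whole construction. In the next two lemmas we fix a $\Lambda$-slack matrix of $P$ and factor it as in Lemma~\ref{lem:flag}. We write $p_{k,j}\in\Lambda^5$ for the vector of a surviving grid vertex, and we denote the form of a facet by the name of that facet. A \emph{$\Lambda$-polygon} is a cyclic sequence in $\Lambda^2$ in which two consecutive points and any third point form an affine basis.

\begin{lemma}\label{lem:product}
After rescaling the rows and changing the basis, there are $\Lambda$-polygons $(a_k)$ and $(b_j)$ such that $p_{k,j}=(1,a_k,b_j)$ for all surviving grid vertices, each $E_i$ is an affine function of $a$, and each $F_j$ is an affine function of $b$. Each polygon is determined up to an affine isomorphism by the rescaling class of the matrix.
\end{lemma}

\begin{proof}
Recall that $p_{k,j}$ lies on $E_{k-1},E_k,F_{j-1},F_j$, and that all other $E$'s and $F$'s take unit values on it. Evaluating at free vertices in rows $j-1,j,j+1$ shows that $F_{j-1},F_j,F_{j+1}$ are independent. The same holds for three consecutive $E$'s.

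Consider the twin $h,h'$ in row $j$, labelled as in Example~\ref{ex:twin}. The facets $h$ and $E_i$ meet in a quadrilateral with vertices $p_{i,j\pm1}$ and $p_{i+1,j\pm1}$. The vectors $p_{i,j-1},p_{i+1,j-1},p_{i,j+1}$ are independent, as $F_{j-1}$ vanishes on the first two only. By Lemma~\ref{lem:flag} they span the fourth. So there is a vector
\[
o=\lambda p_{i,j-1}+\mu p_{i+1,j-1}=p_{i+1,j+1}-\nu p_{i,j+1},
\]
and its residue is nonzero. It is annihilated by $h$ and by $F_{j-2},F_{j-1},F_j,F_{j+1}$. The vertices $p_{i-1,j}$ and $p_{i+2,j}$ form an edge of $P$ that lies on exactly the facets $h,F_{j-1},F_j$. By Lemma~\ref{lem:flag}, $o$ lies in their span. In the same way $h'$ gives a vector $o'$ with nonzero residue, lying in the span of $p_{i+2,j}$ and $p_{i+5,j}$ and annihilated by the same four $F$'s.

The vectors $p_{i-1,j},p_{i+2,j},p_{i+5,j}$ are independent, as $h$ vanishes on the first two only. If the residues of $o$ and $o'$ were proportional, both would be multiples of the residue of $p_{i+2,j}$. This is impossible, because $F_{j+1}(p_{i+2,j})$ is a unit. So $o,o'$ are independent, and $F_{j-2},\dots,F_{j+1}$ lie in their annihilator, a summand of rank three. Any three consecutive ones form a basis of it. As $j$ was arbitrary, all the $F_j$ span a single summand $\Phi$ of rank three. Likewise all the $E_i$ span a summand $\Psi$ of rank three.

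A free vertex lies on only four facets, so these span its annihilator. Together with one more $E_i$ they span all linear forms. Hence $\Psi\cap\Phi$ is generated by one form $\omega$, with nonzero residue. Write $\omega$ in the basis $E_{k-1},E_k,E_{k+1}$, and let $c_k$ be its last coefficient. Then $\omega(p_{k,j})=c_kE_{k+1}(p_{k,j})$, so whether $\omega(p_{k,j})$ is a unit depends only on $k$. By symmetry it also depends only on $j$. By the last sentence of Lemma~\ref{lem:type}, either all these values are units or none is. In the second case the residue of $\omega$ would lie in the span of $E_{k-1},E_k$ for every $k$, and so would be zero. Thus all of them are units, and we rescale so that $\omega(p_{k,j})=1$.

Extend $\omega$ to a basis of $\Psi$ and to a basis of $\Phi$, and use the resulting five forms as coordinates $(\omega,a,b)$. On $\omega=1$ the $E_i$ become affine functions of $a$. Since $c_k$ is a unit, $E_{k-1}$ and $E_k$ have a unique common zero $a_k$. Define $b_j$ similarly. Then $p_{k,j}=(1,a_k,b_j)$. The function $E_i$ vanishes at $a_i,a_{i+1}$ and is a unit at every other $a_k$, so $(a_k)$ is a $\Lambda$-polygon, and so is $(b_j)$. The last claim holds because $\Psi$, $\Phi$ and $\Lambda\omega$ involve no choices.
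\end{proof}

\begin{lemma}\label{lem:ruler}
After affine changes of the coordinates $a$ and $b$, we have $(b_j)=B$ and $(a_k)=A(\ttt)$, for a solution $\ttt$ over $\Lambda$ of the equations of $\Sys_n$.
\end{lemma}

\begin{proof}
Write the form of a cut as $\alpha(a)+\beta(b)$, with $\alpha,\beta$ affine. The cut contains a grid vertex, and the row and the column of this vertex contain free vertices. So the linear parts $\vec\alpha$ and $\vec\beta$ both have nonzero residue.

For the horizontal cut of a test $(k,i,l)$, the incidences show that $\vec\alpha$ annihilates $e_i$ and $a_l-a_k$. Hence $(a_k)$ passes all tests of $A$. Likewise $(b_j)$ passes all tests of $B$.

We next look at the vertices $a_k$ with $k\leq 1$. The ruler test $(i-1,i,i+2)$ gives
\[
e_{i-1}+e_{i+1}=\kappa_ie_i
\]
for some $\kappa_i\in\Lambda$. The test $(i-2,i,i+3)$ then says that $e_{i-2}+e_{i+2}$ is a multiple of $e_i$. Modulo $e_i$ this vector is $(\kappa_{i+1}-\kappa_{i-1})e_{i+1}$, so $\kappa_{i+1}=\kappa_{i-1}$.

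For each calibration cut we write $\alpha_k=\alpha(a_{c+k})$ and $\beta_j=\beta(b_{c'+j})$, and give grid vertices relative to its center. The cut $C_1$ contains $(\pm1,\pm2)$ and $(\pm2,\pm1)$, so $\alpha_1=\alpha_{-1}$ and $\alpha_2=\alpha_{-2}$. Thus $u=\vec\alpha(e_c)=-\vec\alpha(e_{c-1})$, which is a unit because $e_{c-1},e_c$ form a basis. Also
\[
(\kappa_c+1)u=\vec\alpha(e_{c+1})=-\vec\alpha(e_{c-2})=(\kappa_{c-1}+1)u.
\]
Hence all $\kappa_i$ equal one element $\kappa$. In the same way the edges of $(b_j)$, other than the closing edge, satisfy the recurrence with a single coefficient $\kappa'$.

The cut $C_2$ contains $(0,4),(1,4),(3,3),(4,0),(4,1)$. So $\alpha_0=\alpha_1$, $\beta_0=\beta_1$, and
\[
\rho:=\beta_4-\beta_1=\alpha_4-\alpha_1=(\alpha_3-\alpha_1)+(\beta_3-\beta_1).
\]
Here $\rho$ is a unit, because $b_{c'},b_{c'+1},b_{c'+4}$ form an affine basis. Put $u=\alpha_2-\alpha_1$. The recurrence gives $\alpha_3-\alpha_1=(1+\kappa)u$ and $\alpha_4-\alpha_1=\kappa(1+\kappa)u$, and similarly for $\beta$. Therefore $\kappa$ and $\kappa'$ are units, and
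\[
\frac1\kappa+\frac1{\kappa'}=1 .
\]
The cut $C_3$ contains $(-1,4),(1,4),(5,3),(7,0),(7,1)$. The differences of the sequence $a_{c-1},a_{c+1},\dots,a_{c+7}$ satisfy the recurrence with coefficient $\kappa^2-2$. The same computation, applied to this sequence, gives $1/(\kappa^2-2)+1/\kappa'=1$. Hence $(\kappa-2)(\kappa+1)=0$. Now $(\kappa+1)e_i=a_{i+2}-a_{i-1}$ has nonzero residue, so $\kappa+1$ is a unit. We conclude that $\kappa=\kappa'=2$.

Choose affine coordinates in which $a_{-1},a_0,a_1$ and $b_0,b_1,b_2$ are the corresponding points $\bar a_k$. The recurrence then gives $a_k=\bar a_k$ for all $k\leq1$ and $b_j=\bar a_j$ for all $j$. Lemma~\ref{lem:polygon}(1) finishes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Sys$ be a system over $\QQ$ with $X(\Sys)\neq\emptyset$, and let $d\geq4$. There are infinitely many combinatorial types of $d$-polytopes $P$ whose slack system encodes $\Sys$. That is,
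\[
R_P\cong\QQ[\Sys][1/D]
\]
for some $D$ with no zero on $X(\Sys)$, and this isomorphism induces a rational equivalence between the slack realization space of $P$ and $X(\Sys)$.

Consequently, the slack realization spaces of $d$-polytopes are, up to rational equivalence, exactly the nonempty primary basic semialgebraic sets defined over $\QQ$.
\end{theorem}

\begin{proof}
Let $P$ be the $4$-polytope of Lemma~\ref{lem:type}. By Lemma~\ref{lem:normal} it suffices to show that its slack system encodes $\Sys_n$.

Represent every grid vertex by the vector $(1,a_k,b_j)$ given by $A(\ttt)$ and $B$. Represent the crossing point of a cut $h$ on an edge $pq$ with $h(p)<0<h(q)$ by $h(q)p-h(p)q$. Evaluating the functions $E_i$, $F_j$ and the cuts on the vertices of $P$ gives a matrix $S(\ttt)$ whose entries are polynomials in $\ttt$. Its $6$-minors vanish, and by Lemma~\ref{lem:polygon}(1) its entries at the incidences of $P$ are zero in $\QQ[\Sys_n]$. Let $D$ be the product of its other entries. These are all positive on $X(\Sys_n)$. Normalizing $S(\ttt)$ defines a homomorphism
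\[
\varphi:R_P\to\QQ[\Sys_n][1/D].
\]
We check that $\varphi$ is bijective on points with values in a local $\QQ$-algebra $\Lambda$. If $S(\ttt)$ and $S(\ttt')$ are $\Lambda$-slack matrices that differ by a rescaling, then $A(\ttt)$ and $A(\ttt')$ are affinely isomorphic by Lemma~\ref{lem:product}. They share $a_{-1},a_0,a_1$, so they are equal and $\ttt=\ttt'$.

Conversely, take a $\Lambda$-slack matrix $S$, and choose coordinates and $\ttt$ as in Lemmas~\ref{lem:product} and~\ref{lem:ruler}. We claim that $S$ is a rescaling of $S(\ttt)$. The two matrices have the same vectors for the surviving grid vertices. For each facet, the form used in $S(\ttt)$ has nonzero residue, because $A(\ttt)$ and $B$ are $\Lambda$-polygons. The two forms of $E_i$ are affine functions of $a$ vanishing at $a_i$ and $a_{i+1}$, so they agree up to a unit. The same holds for $F_j$. A horizontal or calibration cut contains three corners of a rectangle in the grid and a vertex in a third column, where the three points $a_k$ involved form an affine basis. These four vectors are independent, so the two forms of the cut agree up to a unit. Vertical cuts are symmetric. Finally, the vector $h(q)p-h(p)q$ of a crossing point has nonzero residue, since $h(q)$ is a unit, and it is annihilated by all facets through that vertex. By Lemma~\ref{lem:flag} it agrees up to a unit with the vector in $S$. This proves the claim.

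In particular $D(\ttt)$ is a unit. By \eqref{eq:strict}, the variable of each constraint (S) is a nonzero rational multiple of a factor of $D$, so it is a unit too. Thus $\ttt$ is a $\Lambda$-point of $\QQ[\Sys_n][1/D]$ mapping to $S$. By Lemma~\ref{lem:local}, $\varphi$ is an isomorphism.

If $\ttt\in X(\Sys_n)$, then the normalization of $S(\ttt)$ lies in $\Sigma_P$. Conversely, suppose that $\ttt$ is a real point for which it lies in $\Sigma_P$. Let $h$ be the cut, in row $j$, of the strict test $(i-1,i,i+2)$ of a constraint $x<0$. Consider the entries of $S(\ttt)$ for the vertices $(i+2,j)$, $(i-1,j-1)$ and the facets $h$, $F_{j+1}$. Three of them are positive constants, and by \eqref{eq:strict} the fourth is a positive multiple of $-x$. The sign of their product is unchanged by rescaling, so $x<0$. Hence $\ttt\in X(\Sys_n)$.

This proves the theorem for $d=4$, where increasing $N$ gives infinitely many types. Passing to a pyramid adds a $1\times1$ diagonal block to the slack matrix. The new entry is normalized to $1$, so $R_P$ and $\Sigma_P$ do not change. This gives all $d\geq4$. The last statement follows since every $\Sigma_P$ is the solution set of a system.
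\end{proof}

\begin{remark}
The theorem fails for $d\leq3$, where $\mathcal R(P)$ is a cell \cite{RG96} and so $\Sigma_P$ is connected. The localization at $D$ cannot be omitted either, since $R_P$ is generated by units and $\QQ[x]$ is not.
\end{remark}

\section{Applications}\label{sec:apps}

We close with three kinds of consequences of Theorem~\ref{thm:main}.

\subsection{Projectively unique polytopes}
By Theorem~\ref{thm:GMTW}, a polytope whose slack realization space is a point is projectively unique.

\begin{corollary}\label{cor:unique}
Let $d\geq4$ and let $\theta$ be a real algebraic number. There are infinitely many projectively unique $d$-polytopes that are realizable over a subfield $\mathbb K\subseteq\RR$ if and only if $\theta\in\mathbb K$. In particular, the McMullen--Shephard conjecture is false.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the minimal polynomial of $\theta$, together with two rational bounds isolating this root. Then $\Sigma_P$ is a single point, and its coordinates lie in $\mathbb K$ exactly when $\theta$ does. A realization over $\mathbb K$ gives a point of $\Sigma_P$ over $\mathbb K$ by normalization. Conversely, take such a point and divide each row by its sum. The result is a slack matrix over $\mathbb K$, whose rows are the vertices of a realization \cite[Lemma 2.1]{GMTW19}.
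\end{proof}

In dimension at most three there are only finitely many projectively unique polytopes (see \cite{AZ15}). So the question of Perles and Shephard has a positive answer exactly for $d\leq3$.

\subsection{Non-radical and binomial slack ideals}
Since $I_P$ is saturated, \eqref{eq:torus} shows that it is radical if and only if $R_P\otimes\CC$ is reduced, and prime if and only if this ring is a domain. The authors of \cite{GMTW20} noted that every binomial slack ideal they had met was a \emph{pure difference} ideal, generated by differences of monomials.

\begin{corollary}
There are infinitely many projectively unique $4$-polytopes with each of the following properties:
\begin{enumerate}
\item the slack ideal is not radical;
\item the slack ideal is prime and binomial, but not a pure difference ideal.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take the system $x^2=0$. Since $D(0)\neq0$, we get $R_P\cong\QQ[x]/\langle x^2\rangle$.

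For (2), take the system $x=0$, so that $R_P\cong\QQ$ and $I_P$ is prime. In the Laurent ring, $I_P$ is generated by the binomials that set each entry of the normalized matrix equal to a constant. Saturations of binomial ideals by the variables are binomial \cite{ES96}, so $I_P$ is binomial. If it were a pure difference ideal, it would vanish at the all-ones point, and $S(\ttt)$ would be a rescaling of a $0/1$ matrix. But $F_j(b_l)=(l-j)(l-j-1)$ for $j<N$. So free vertices in rows $2$ and $3$ and the facets $F_0,F_4$ give the submatrix $\left[\begin{smallmatrix}2&6\\6&2\end{smallmatrix}\right]$, which is not a rescaling of the all-ones matrix.
\end{proof}

\subsection{Classical realization spaces}
In the classical model, the only parameters that remain beyond those of $X$ are the four that choose a hyperplane at infinity.

\begin{corollary}
For every nonempty primary basic semialgebraic set $X$ defined over $\QQ$, there is a $4$-polytope $P$ such that $\mathcal R(P)$ is homeomorphic to $X\times\RR^4$.
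\end{corollary}

\begin{proof}
Let $P$ be the polytope constructed above. Every vertex misses some $E_i$, any two $E_i$ miss a common free vertex, and every facet misses some vertex. So the non-incidence graph is connected. By Theorem~\ref{thm:GMTW}, a point of $\mathcal R(P)$ is therefore represented by $\operatorname{diag}(u)^{-1}S_P(\mathbf s)$ for a unique $\mathbf s\in\Sigma_P$ and a unique positive vector $u$ in the column span of $S_P(\mathbf s)$ with coordinate sum $1$. This correspondence is continuous in both directions.

The five columns of a flag give a basis of the column span that depends continuously on $\mathbf s$. In this basis the possible $u$ form the interior of a $4$-polytope whose inequalities depend continuously on $\mathbf s$. The sum of all columns, scaled to have coordinate sum $1$, is a continuous choice of interior point. Radial rescaling from this point gives $\mathcal R(P)\cong\Sigma_P\times\RR^4\cong X\times\RR^4$.
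\end{proof}

\begin{thebibliography}{GMTW20}

\bibitem[AAM22]{AAM} M.~Abrahamsen, A.~Adamaszek and T.~Miltzow, \emph{The art gallery problem is $\exists\RR$-complete}, J. ACM 69 (2022).

\bibitem[AP16]{AP16} K.~A. Adiprasito and A.~Padrol, \emph{A universality theorem for projectively unique polytopes and a conjecture of Shephard}, Israel J. Math. 211 (2016), 239--255.

\bibitem[AZ15]{AZ15} K.~A. Adiprasito and G.~M. Ziegler, \emph{Many projectively unique polytopes}, Invent. Math. 199 (2015), 581--652.

\bibitem[Cox69]{Cox} H.~S.~M. Coxeter, \emph{Affinely regular polygons}, Abh. Math. Sem. Univ. Hamburg 34 (1969), 38--58.

\bibitem[ES96]{ES96} D.~Eisenbud and B.~Sturmfels, \emph{Binomial ideals}, Duke Math. J. 84 (1996), 1--45.

\bibitem[GMTW19]{GMTW19} J.~Gouveia, A.~Macchia, R.~R. Thomas and A.~Wiebe, \emph{The slack realization space of a polytope}, SIAM J. Discrete Math. 33 (2019), 1637--1653; arXiv:1708.04739.

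\bibitem[GMTW20]{GMTW20} J.~Gouveia, A.~Macchia, R.~R. Thomas and A.~Wiebe, \emph{Projectively unique polytopes and toric slack ideals}, J. Pure Appl. Algebra 224 (2020); arXiv:1808.01692.

\bibitem[GPRT17]{GPRT17} J.~Gouveia, K.~Pashkovich, R.~Z. Robinson and R.~R. Thomas, \emph{Four-dimensional polytopes of minimum positive semidefinite rank}, J. Combin. Theory Ser. A 145 (2017), 184--226.

\bibitem[Laf03]{Laf} L.~Lafforgue, \emph{Chirurgie des grassmanniennes}, CRM Monograph Series 19, Amer. Math. Soc., 2003.

\bibitem[LV13]{LV} S.~H. Lee and R.~Vakil, \emph{Mn\"ev--Sturmfels universality for schemes}, in A Celebration of Algebraic Geometry, Clay Math. Proc. 18 (2013), 457--468.

\bibitem[McM76]{McM} P.~McMullen, \emph{Constructions for projectively unique polytopes}, Discrete Math. 14 (1976), 347--358.

\bibitem[Mn\"e88]{Mnev} N.~E. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, in Topology and Geometry: Rohlin Seminar, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

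\bibitem[PS74]{PS74} M.~A. Perles and G.~C. Shephard, \emph{A construction for projectively unique polytopes}, Geom. Dedicata 3 (1974), 357--363.

\bibitem[RG96]{RG96} J.~Richter-Gebert, \emph{Realization Spaces of Polytopes}, Lecture Notes in Math. 1643, Springer, 1996.

\end{thebibliography}
\end{document}
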